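\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\numberwithin{equation}{subsection}
\newcommand{\RV}{\mathrm{RV}}
\newcommand{\VF}{\mathrm{VF}}
\newcommand{\Kp}{\operatorname{K}_+}
\newcommand{\Isp}{I_{\mathrm{sp}}}
\newcommand{\LL}{\mathfrak L}
\newcommand{\ZZ}{\mathbb Z}
\renewcommand{\AA}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dlog}{\operatorname{dlog}}
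\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}

\title{Integration in finitely ramified fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Hrushovski--Kazhdan isomorphism in mixed characteristic for semi-algebraic sets over a discretely valued field, evaluated in all of its unramified henselian extensions. Their Grothendieck semiring, with or without volume forms, is that of the leading term sort modulo the same single relation as in residue characteristic zero. No higher residue rings, sections, perfections or localizations occur, and the answer depends only on the residue field. The main ingredient is a local strong factorization theorem for smooth models over an arbitrary discrete valuation ring.
\end{abstract}

\maketitle

\section{Introduction}

Hrushovski and Kazhdan~\cite{HK} turned motivic integration into a classification problem: determine the semiring of definable sets up to definable bijection. For algebraically closed valued fields of residue characteristic zero, they showed that it is the corresponding semiring of the leading term sort $\RV$, modulo one relation $\Isp$. Stout and Vermeulen~\cite{SV} proved the same for every effective $1$-h-minimal theory of equicharacteristic zero.

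In mixed characteristic several motivic measures are known. Sebag~\cite{Se} and Loeser--Sebag~\cite{LS} integrate on Greenberg schemes, where Frobenius twists lead one to invert universal homeomorphisms~\cite{NS}. Cluckers and Loeser~\cite{CL} work with all higher residue rings. These theories attach an invariant to a set, but do not say when two sets are isomorphic. A universality theorem is known for $p$-adic fields~\cite{CH}, where the residue field is finite. Stout and Vermeulen ask for a mixed characteristic version of their isomorphism~\cite[\S1.2]{SV}. They point out that even the statement is unclear, because the inverse of Frobenius is definable on a perfect residue field and does not lift.

We formulate and prove such an isomorphism for finitely ramified fields. We work with quantifier-free sets, and we ask that a bijection hold over all residue fields at once, the imperfect ones included. This removes the inverse of Frobenius. With these conventions the statement is the same as in residue characteristic zero.

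\subsection{Main results}

Let $K$ be a field of characteristic zero with a discrete valuation $v$, valuation ring $\cO$, uniformizer $\pi$ and residue field $k$. The field $k$ is arbitrary. An \emph{unramified extension} of $K$ is a henselian valued extension $L$ whose maximal ideal $\cM_L$ is generated by $\pi$ and whose residue field is separable over $k$. Its value group may have any rank. For $K=\mathbb Q$ with the $p$-adic valuation, these are all the henselian fields of characteristic zero in which $v(p)$ is the least positive value.

Let $\Kp\VF$ be the semiring of semi-algebraic sets over $K$, up to semi-algebraic maps that are bijective in every unramified extension. Let $\Kp\RV[*]$ be its analogue for the leading term sort, graded by a bound on the dimension. Precise definitions are in Section~\ref{sec:prelim}. Write $[1]_n$ for a point in degree $n$, and $\rho$ for the class in degree one of $P=\{\xi\in\RV^\times\mid v(\xi)>0\}$. Let $\Isp$ be the congruence generated by $[1]_1\sim[1]_0+\rho$.

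\begin{thm}\label{thm:main}
Lifting from $\RV$ to the valued field induces an isomorphism of semirings, with inverse
\[
\int\colon \Kp\VF\longrightarrow \Kp\RV[*]/\Isp .
\]
\end{thm}

The same holds with volume forms, taken up to functions of valuation zero. This is the variant denoted by $\mu_\Gamma$ in~\cite{SV}. The relation $\Isp^\mu$ identifies $[1]_1$ with $P$, where $P$ carries the weight $v(\xi)$.

\begin{thm}\label{thm:measures}
Lifting induces an isomorphism of graded semirings, with inverse
\[
\int\colon \Kp\mu_\Gamma\VF[*]\longrightarrow \Kp\mu_\Gamma\RV[*]/\Isp^\mu .
\]
\end{thm}

The right-hand sides are defined in terms of $k$ alone. So we obtain an Ax--Kochen--Ershov principle for formulas that holds at every prime and does not see the ramification index.

\begin{cor}
Up to isomorphism, $\Kp\VF$ and $\Kp\mu_\Gamma\VF[*]$ depend only on the residue field of $K$.
\end{cor}

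The proofs in~\cite{HK,SV} integrate one variable at a time around centres of balls. That method is not available here. If the residue of $u$ is transcendental and $\operatorname{char}k=p$, the ball $\{y\mid v(y^p-u)>0\}$ has no centre in the henselization of $K(u)$. We use smooth models instead, and compare them by the following theorem. It holds in every characteristic and for infinitely generated residue fields.

\begin{thm}[Theorem~\ref{thm:fact}]
Let $V$ be a smooth variety over a discretely valued field, and let $x$ be an unramified point of $V$ with value group $\ZZ$. Any two smooth models of $V$ on which $x$ is centred have, near the centre of $x$, a common refinement by dilatations along smooth centres.
\end{thm}

The natural attempt is to dilate along the centre of $x$ in both models. But the two towers need not meet, since the residue field of $x$ can be an infinite inseparable extension. We dilate instead along the closure of a small ball around $x$. This centre is stable under Taylor expansion, which forces it to be smooth at the relevant point.

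That last step is Seidenberg's argument on differential ideals~\cite{Sei}. The existence of smooth models is due to N\'eron~\cite{BLR}. In characteristic zero, local strong factorization along arbitrary valuations is due to Cutkosky~\cite{Cu} and Karu~\cite{Ka}. Our use of weak factorization to construct an additive invariant follows Bittner~\cite{Bi}, Nicaise--Shinder~\cite{NSh} and Kontsevich--Tschinkel~\cite{KT}. Resolution and weak factorization are applied only over $K$, never over $k$ or $\cO$.

\subsection{Further avenues}

Our theorems do not answer the whole question of~\cite{SV}. They say nothing about infinitely ramified fields such as $\mathbb C_p$ or other perfectoid fields. The towers in Section~\ref{sec:fact} terminate because each step lowers a non-negative integer, and this fails for dense value groups. Nor do they describe the sets defined with quantifiers in one fixed field, such as the set of $p$-th powers in $W(\overline{\mathbb F}_p)$.

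\subsection{Outline}

Section~\ref{sec:prelim} defines the two semirings. Section~\ref{sec:fact} proves the factorization theorem. Section~\ref{sec:int} proves Theorem~\ref{thm:main}, and Section~\ref{sec:measures} adds volume forms.

\section{Preliminaries}\label{sec:prelim}

Varieties are reduced, separated and of finite type. On a $k$-variety we only ever consider points whose residue field is separable over $k$. With this convention, every constructible set has a finite partition into smooth subvarieties.

\subsection{Semi-algebraic sets}

Let $V$ be a $K$-variety. A \emph{type} $\xi$ on $V$ is a point of $V$ together with a valuation on its residue field $K(\xi)$, such that the henselization $K(\xi)^h$ is an unramified extension of $K$. We write $\cO_\xi$ for the valuation ring and $S(V)$ for the set of types.

A subset of $S(V)$ is \emph{semi-algebraic} if on each affine open it is a finite Boolean combination of conditions $v(f)\geq v(g)$, with $f,g$ regular. By the compactness theorem, these are the clopen sets of a compact Hausdorff topology on $S(V)$. For such a set $X$ and an unramified extension $L$, let $X(L)$ be the set of points of $V(L)$ whose type lies in $X$.

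\begin{defn}
A morphism of varieties $q\colon V'\to V$ is a \emph{bijection} from a semi-algebraic $G\subset S(V')$ to a semi-algebraic $X\subset S(V)$ if it maps $G(L)$ bijectively onto $X(L)$ for every unramified extension $L$. Two sets are \emph{isomorphic} if some $G$ has a bijection to each of them. The isomorphism classes form the semiring $\Kp\VF$ under disjoint union and product.
\end{defn}

Fibre products show that isomorphism is an equivalence relation. Any bijection with semi-algebraic graph gives an isomorphism.

\begin{lem}\label{lem:hens}
A bijection $q\colon G\to X$ is a homeomorphism on types, and $K(\xi')\subset K(q\xi')^h$ for all $\xi'\in G$.
\end{lem}

\begin{proof}
Let $\xi\in X$. Its tautological point over $K(\xi)^h$ has a preimage in $G(K(\xi)^h)$. Let $\xi'\in G$ be any type over $\xi$. By injectivity over $K(\xi')^h$, the tautological point of $\xi'$ is that preimage. This gives the inclusion and shows that $q$ is bijective on types. Both spaces are compact Hausdorff.
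\end{proof}

\subsection{Sets in $\RV$}

A \emph{leading term structure} over $k$ consists of a separable extension $\ell/k$, an exact sequence of abelian groups
\[
1\to\ell^\times\to\RV^\times\xrightarrow{\,v\,}\Gamma\to0
\]
with $\Gamma$ ordered, and an element $\pi\in\RV^\times$ of least positive value. Each unramified extension $L$ gives one, with $\RV^\times=L^\times/(1+\cM_L)$ and quotient map $\operatorname{rv}$.

An \emph{$\RV$-set} is a subset of $(\RV^\times)^m$ defined by a finite Boolean combination of conditions of two kinds:
\begin{itemize}
\item a Laurent monomial in $\pi$ and the coordinates has value $\geq0$;
\item finitely many such monomials lie in $\ell^\times$ and satisfy a given polynomial equation over $k$.
\end{itemize}
Isomorphisms are defined as above, using coordinate projections that are bijective in every leading term structure. We regard $k$-varieties as $\RV$-sets by cutting them into subvarieties of tori.

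A tuple generates a leading term substructure. Applying bijectivity in that substructure gives the following.
\begin{equation}\label{eq:gen}
\text{Under a bijection, a point lies in the structure generated by its image.}
\end{equation}

\begin{lem}\label{lem:normal}
Every $\RV$-set is a finite disjoint union of sets of the form $Z\times P^r$, with $Z\subset\mathbb G_{m,k}^{m-r}$ locally closed, each after a change of coordinates $\xi\mapsto\pi^a\xi^A$ with $a\in\ZZ^m$ and $A\in\mathrm{GL}_m(\ZZ)$.
\end{lem}

\begin{proof}
The values of the monomials that occur are affine functions on $\ZZ^m$. Homogenize them, and choose a unimodular fan in $\mathbb R^m\times\mathbb R_{\geq0}$ on whose open cones they have constant signs. The lattice points of height one in such a cone form the empty set or a set $a+\ZZ_{>0}e_1+\dots+\ZZ_{>0}e_r$, where the $e_i$ are part of a basis of $\ZZ^m$. These sets partition $\ZZ^m$. The partition and the signs remain valid in every $\Gamma$, since they are universal statements and each finitely generated subgroup of $\Gamma$ containing $v(\pi)$ embeds in a $\ZZ$-group.

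After a change of coordinates, the preimage of such a set is $\Gm^{m-r}\times P^r$. A monomial of value zero on it involves only the first $m-r$ coordinates. So the conditions of the second kind cut out a constructible subset of $\Gm^{m-r}$.
\end{proof}

The \emph{dimension} of an $\RV$-set is the largest $\dim Z+r$ that occurs. It is the maximum, over all points, of $\operatorname{trdeg}(\ell/k)+\operatorname{rank}(\Gamma/\ZZ)$ for the structure that the point generates. By~\eqref{eq:gen} it is an isomorphism invariant.

Let $\Kp\RV[n]$ be the semigroup of classes $[R]_n$ of $\RV$-sets of dimension at most $n$, and put $\Kp\RV[*]=\bigoplus_n\Kp\RV[n]$. Multiplication by $\pi$ maps $\{v\geq0\}$ onto $P$. Hence
\begin{equation}\label{eq:basic}
\rho=[\Gm]_1+\rho,\qquad [\AA^1]_1\equiv[\Gm]_1+\rho+[1]_0\equiv[1]_1\pmod{\Isp}.
\end{equation}

\section{Factorization of models}\label{sec:fact}

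In this section $K$ may have any characteristic, and $V$ is a smooth $K$-variety of pure dimension $n$.

\subsection{Models and dilatations}

A \emph{discrete point} $x$ of $V$ is a type with value group $\ZZ$. We write $s\in V$ for the underlying point, and $v_x(f)\in\ZZ\cup\{\infty\}$ for the value of $f\in\cO_{V,s}$.

A \emph{model} of $V$ is a smooth separated $\cO$-scheme $\cU$ of finite type with an open immersion $\cU_K\to V$. A type $\xi$ is \emph{centred} on $\cU$ if it extends to a morphism $\Spec\cO_\xi\to\cU$. Its \emph{centre} is the image $c\in\cU_k$ of the closed point. The residue field at $c$ is separable over $k$, so the closure of $c$ is smooth at $c$.

Let $Z\subset\cU_k$ be smooth and closed, with ideal $J\ni\pi$. The \emph{dilatation} $\cU_Z=\Spec\cO_\cU[J/\pi]$ is again a model. Indeed, locally there are \'etale coordinates with $J=(\pi,z_1,\dots,z_e)$, and replacing $z_1,\dots,z_e$ by $z_1/\pi,\dots,z_e/\pi$ gives \'etale coordinates on $\cU_Z$. The types centred on $\cU_Z$ are those whose centre on $\cU$ lies in $Z$.

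A \emph{step at $x$} consists of shrinking $\cU$ around the centre $c$ of $x$ and dilating along a smooth $Z\ni c$. If $\cU=\Spec A$, we may also perform the step without shrinking, by passing to $A[J/\pi]$. This ring is smooth at the new centre and has the same generic fibre as $A$.

\begin{lem}\label{lem:steps}
Let $x$ be a discrete point.
\begin{enumerate}
\item There is a model on which $x$ is centred.
\item Let $f\in\cO_{V,s}$ and $m\leq v_x(f)$ with $m\in\ZZ$. Start from any such model and perform steps along the closure of the centre. Then $f/\pi^m$ eventually becomes regular at the centre. It becomes a unit if $m=v_x(f)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is N\'eron's smoothening: a flat affine $\cO$-scheme of finite type with smooth generic fibre, on which $x$ is centred, becomes smooth at the centre after finitely many dilatations. See \cite[\S3.6]{BLR} or \cite[Tag 0BJ1]{Stacks}.

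For (2), a regular function of positive value vanishes at the centre, so it is divisible by $\pi$ after one step. This settles the case of regular $f$. In general $f=g/h$ with $g,h$ regular and $v_x(h)$ finite. First make $h$ a unit times a power of $\pi$, and then treat $g$.
\end{proof}

\subsection{Common refinements}

\begin{thm}\label{thm:fact}
Let $x$ be a discrete point centred on two models $\cU_1$ and $\cU_2$. After finitely many steps at $x$ on each, the two models agree near the centre of $x$.
\end{thm}

\begin{proof}
\emph{A common generic fibre.} Take the $\cU_i$ affine and irreducible. Choose an affine open $\Spec B\ni s$ that is principal in both generic fibres and has \'etale coordinates $y_1,\dots,y_n$. Say it is the locus $g_i\neq0$ in $\cU_{i,K}$. By Lemma~\ref{lem:steps}, after steps without shrinking, $g_i$ is a power of $\pi$ times a regular function that does not vanish at the centre. Invert that function. We obtain finitely generated $\cO$-algebras $A_1,A_2\subset B$ with $A_i[1/\pi]=B$, on which $x$ is centred at smooth points.

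\emph{Taylor expansion.} For $m\geq0$, let $\Phi\colon B\to B[[h_1,\dots,h_n]]$ be the unique $K$-algebra map with $\Phi(y)=y+\pi^mh$ and $\Phi\equiv\mathrm{id}\bmod(h)$. Write $\Phi(f)=\sum_\alpha\theta_\alpha(f)h^\alpha$. Then $\theta_\alpha\theta_\beta=\binom{\alpha+\beta}{\alpha}\theta_{\alpha+\beta}$. Call a subring or an ideal \emph{stable} if all $\theta_\alpha$ preserve it.

We claim that $A_1$ and $A_2$ are stable for suitable $m$. Write $B=K[y,b]/(F)$, where the matrix $\partial F/\partial b$ is square and invertible. Then $\delta=\Phi(b)-b$ solves an equation $\delta=Q(\pi^mh,\delta)$. Here $Q$ has coefficients in $B$, and each of its monomials has degree at least one in $h$ or at least two in $\delta$. Put $m=2e$ and $\delta=\pi^e\delta'$. For large $e$ the equation for $\delta'$ has coefficients in $A_i$, so $\delta'$ has entries in $A_i[[h]]$. Each generator $a$ of $A_i$ is a polynomial in $y,b$ over $K$. Therefore $\Phi(a)-a\in A_i[[h]]$ for large $e$. Fix such an $m$.

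\emph{The centre to be dilated.} Let $A\subset B$ be any stable finitely generated $\cO$-algebra with $A[1/\pi]=B$, on which $x$ is centred at a smooth point $\fc$. Put
\[
J=\{f\in A\mid \theta_\alpha f\in\fc\text{ for all }\alpha\}.
\]
This is the largest stable ideal contained in $\fc$, and it contains $\pi$. The ring $A/J$ embeds in $\kappa(\fc)[[h]]$. Since $\kappa(\fc)$ is separable over $k$, the scheme $Z=\Spec A/J$ is integral and generically smooth. Let $d$ be its dimension.

We show that $Z$ is smooth at $\fc$. Let $I$ be the $d$-th Fitting ideal of $\Omega_{Z/k}$, which is nonzero. For each $N$, the map $\Phi$ extends to an automorphism of $(A/J)[h]/(h)^N$ over $k[h]/(h)^N$. This automorphism preserves the Fitting ideals of the relative differentials. Hence $I$ is stable. By the maximality of $J$, it is not contained in $\fc/J$. So $\Omega_{Z/k}$ has $d$ generators at $\fc$, and $Z$ is smooth there.

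Thus $A'=A[J/\pi]$ is a step at $x$. It is stable because $J$ is, and we can repeat the construction.

\emph{Termination.} Let $z_1,\dots,z_n$ be \'etale coordinates for $A$ at $\fc$, and put
\[
\Delta(A)=v_x\bigl(\det(\pi^m\,\partial z_j/\partial y_i)\bigr).
\]
This does not depend on $z$. It is finite, as $y$ and $z$ are both \'etale coordinates on $V$ at $s$. It is non-negative, as $A$ is stable. The coordinates of a dilatation show that $\Delta(A')=\Delta(A)-(n-d)$. So after finitely many steps we have $d=n$, that is, $JA_\fc=\pi A_\fc$.

\emph{The last ring.} Put
\[
B^\circ=\{f\in B\mid v_x(\theta_\alpha f)\geq0\text{ for all }\alpha\}.
\]
We have $A\subset B^\circ$, and we claim that $B^\circ\subset A_\fc$. The map $\Phi$ extends to $A_\fc\to A_\fc[[h]]$, and $JA_\fc$ consists of the elements $g$ with all $\theta_\alpha g\in\fc A_\fc$. Write $f\in B^\circ$ as $g/\pi^a$, with $g\in A_\fc$ and $a\geq0$ minimal. If $a>0$ then $g\in JA_\fc=\pi A_\fc$, a contradiction.

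So $A_\fc$ is the localization of $B^\circ$ at the prime ideal $\{v_x>0\}$. This description does not involve the ring we started from. Hence the towers over $A_1$ and $A_2$ end with the same local ring.
\end{proof}

\subsection{Models with boundary}

A \emph{pair} $(V,D)$ consists of $V$ and a simple normal crossings divisor $D$. A \emph{log model} of it is a model on which the closure of $D$ is locally given by $t_1\cdots t_r=0$, with the $t_j$ part of a system of \'etale coordinates. We call the $t_j$ \emph{boundary coordinates}.

A smooth $Z\subset\cU_k$ is \emph{admissible} if it is locally cut out by some members of such a system. The dilatation along $Z$ is then a log model. Every smooth subvariety of a boundary stratum of $\cU_k$ is admissible. In particular, the steps of Lemma~\ref{lem:steps}(2) are admissible.

\begin{cor}\label{cor:logfact}
Every discrete point $x$ of $V$ is centred on a log model. Any two such log models agree near the centre of $x$ after finitely many admissible steps at $x$.
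\end{cor}

\begin{proof}
Let $Y$ be the intersection of the $r$ components of $D$ through $s$. Then $x$ is a discrete point of $Y$.

\emph{Existence.} By Lemma~\ref{lem:steps}(1) and its proof, there are an affine open $\Spec B\ni s$ on which $D$ is given by $t_1\cdots t_r=0$, and an affine model $\cY$ of $Y$ with $\cY_K=\Spec B/(t)$ on which $x$ is centred. Choose a finitely generated $A\subset B$ that contains the $t_j$, satisfies $A[1/\pi]=B$, and maps onto $\cO(\cY)$. For large $a$, the kernel of $A\to\cO(\cY)$ is contained in $\pi^{-a}(t)A$. Put $t'=t/\pi^a$ and $A'=A[t']$. Then $A'/(t')=\cO(\cY)$. The ring $A'$ is flat of relative dimension $n$, and along $\cY$ its differentials are generated by the $dt_j'$ and $n-r$ other elements. So it is a log model near $\cY$.

\emph{Comparison.} Let $\cU_1,\cU_2$ be log models. By Lemma~\ref{lem:steps}(2) we may assume that only the $r$ components through $s$ pass through the centres. Let $t_j$ and $t_j'$ be their equations on $\cU_1$ and $\cU_2$. Take $\cU_2=\Spec A_2$, and let $R$ be the local ring of $\cU_1$ at the centre. After more steps on $\cU_1$, we have $A_2\subset R[1/\pi]$ and $t_j'/t_j\in\pi^\ZZ R^\times$. These two properties persist under further admissible steps, provided that those on $\cU_2$ are performed without shrinking.

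The closures $\cY_i$ of $Y$ in $\cU_i$ are models of $Y$. A smooth centre in $\cY_{i,k}$ is admissible for $\cU_i$, and dilating $\cU_i$ along it induces the dilatation of $\cY_i$. By Theorem~\ref{thm:fact} we may therefore assume that $\cY_1=\cY_2$ near the centre. Then each generator of $A_2$ lies in $R+\pi^{-b}(t)R$ for some $b$.

Dilating along $\{\pi=t_j=0\}$ replaces $t_j$ by $t_j/\pi$ and does not change the stratum. After doing this often enough on $\cU_1$, we have $A_2\subset R$ and $t_j'\in\pi^{a_j}t_jR^\times$ with $a_j\geq0$. Now dilate $\cU_2$ along $\{\pi=t'_j=0\}$ exactly $a_j$ times. Near the centre we obtain a birational morphism $\cU_1\to\cU_2$ that is an isomorphism on the strata and on their normal bundles. It is \'etale, so it is a local isomorphism.
\end{proof}

\section{The integration map}\label{sec:int}

From now on $K$ has characteristic zero.

\subsection{The lifting map}

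For a smooth $\cO$-scheme $\cY$ and a constructible $Z\subset\cY_k$, let $\tube{Z}_\cY$ be the set of types centred in $Z$. We use the following form of Hensel's lemma. If an \'etale map $\cY'\to\cY$ sends $Z'$ isomorphically onto $Z$, then it is a bijection $\tube{Z'}_{\cY'}\to\tube{Z}_\cY$.

\begin{lem}\label{lem:tubes}
Let a $k$-variety $Z$ be immersed in $\cY_k$ and in $\cY_k'$, where $\cY$ and $\cY'$ are smooth of the same relative dimension $d$. Then $\tube{Z}_\cY\cong\tube{Z}_{\cY'}$.
\end{lem}

\begin{proof}
After a partition, $Z$ is smooth and has \'etale coordinates. Lift them to $\cY$ and $\cY'$, and complete them by functions that vanish on $Z$. This gives \'etale maps $\cY,\cY'\to\AA^d$ that agree on $Z$. Their fibre product contains a copy of $Z$ and is \'etale over both.
\end{proof}

A \emph{frame of dimension $n$} is a smooth $\cO$-scheme $\cY$ of relative dimension $n-r$, together with the integer $r$. For an $\RV$-set $R\subset\cY_k\times(\RV^\times)^r$, put
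\[
\tube R=\{(y,t)\in\cY(\cO_L)\times(L^\times)^r\mid(\bar y,\operatorname{rv}t)\in R\}.
\]
This is semi-algebraic. Smooth $k$-varieties lift locally to smooth $\cO$-schemes. So, by Lemma~\ref{lem:normal}, every $\RV$-set of dimension at most $n$ is a finite disjoint union of sets isomorphic to subsets of frames of dimension $n$.

\begin{prop}\label{prop:lift}
If $R$ and $R'$ are isomorphic $\RV$-sets in frames of dimension $n$, then $\tube R\cong\tube{R'}$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:normal} to a set with bijections to $R$ and $R'$. We may then assume that both are bijective images of $Z\times P^e$. For $R\subset\cY_k\times(\RV^\times)^r$, the bijection has the form
\[
(z,\xi)\longmapsto\bigl(g(z),\ u(z)\pi^a\xi^A\bigr),
\]
with $u\colon Z\to\Gm^r$, $a\in\ZZ^r$ and $A$ an integer $r\times e$ matrix.

Take a point at which the $v(\xi_i)$ are linearly independent modulo $\ZZ$. By~\eqref{eq:gen}, the rows of $A$ span $\ZZ^e$. Monomial changes of the coordinates $t$, with powers of $\pi$ allowed, induce isomorphisms of $\tube R$. So we may assume that $a=0$ and that $A$ is the identity on top of a zero matrix. Rescaling $\xi$ by the first $e$ entries of $u$, the map becomes $(z,\xi)\mapsto(g_1(z),\xi)$, with $g_1\colon Z\to\cY_k\times\Gm^{r-e}$.

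The map $g_1$ is injective, and by~\eqref{eq:gen} it preserves residue fields. So it is an immersion after a partition of $Z$. Then $\tube R$ is the product of $(\cM\setminus\{0\})^e$ with the tube of $Z$ in a smooth $\cO$-scheme of relative dimension $n-e$. The same is true of $\tube{R'}$, and Lemma~\ref{lem:tubes} applies.
\end{proof}

Thus $[R]_n\mapsto[\tube R]$ is a well-defined morphism of semirings. It sends $[1]_1$ to $[\cM]$, and $[1]_0+\rho$ to $[\{0\}]+[\cM\setminus\{0\}]$. So it descends to
\[
\LL\colon\Kp\RV[*]/\Isp\longrightarrow\Kp\VF .
\]
The rest of this section constructs its inverse.

\subsection{Integration on cylinders}

Let $(V,D)$ be a pair of dimension $n$. Call a type $\xi$ \emph{bounded} if the valuation ring $\cO_\xi[1/\pi]$ has a centre $s$ on $V$. This is automatic when $V$ is proper. The residue field of $\cO_\xi[1/\pi]$ carries a $\ZZ$-valued valuation, whose restriction to $K(s)$ is a discrete point $x(\xi)$. The type $\xi$ is centred on a model exactly when $x(\xi)$ is, and the two centres agree.

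A \emph{cylinder} is a semi-algebraic set of bounded types that is a union of fibres of $\xi\mapsto x(\xi)$. For example, if $V$ is proper and $g\colon V\to\PP^1$ is a morphism, then $\{v(g)\geq0\}$ is a cylinder.

A \emph{cell} is a log model $\cU$ with a constructible set $C\subset\cU_k$. Its \emph{tube} is the cylinder $\tube C_\cU$. Let $C_r$ be the set of points of $C$ on exactly $r$ boundary components. The \emph{class} of the cell is
\[
\cl(\cU,C)=\sum_r\,[C_r]_{n-r}\,\rho^r .
\]
Along a boundary stratum $\cY$, both $\cU$ and $\cY\times\AA^r$ are locally \'etale over $\AA^n$, compatibly with the boundary coordinates. So the proof of Lemma~\ref{lem:tubes} gives
\begin{equation}\label{eq:liftcell}
\LL\cl(\cU,C)=\bigl[\,\tube C_\cU\setminus D\,\bigr].
\end{equation}

To \emph{refine} a cell $(\cU,C)$, we partition $C$ into finitely many constructible parts. Some parts are kept as cells. Each of the others must be an admissible centre $Z$ in an open subset of $\cU$, and is replaced by the cell $(\cU_Z,\cU_{Z,k})$. The new tubes partition the old one. We identify cells that differ by shrinking $\cU$ around $C$.

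\begin{lem}\label{lem:refine}
\begin{enumerate}
\item Refinement preserves the sum of the classes modulo $\Isp$.
\item Any two finite sequences of refinements of a cell have a common continuation.
\item Any cylinder contained in the tube of a cell becomes a union of tubes after finitely many refinements.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $Z$ be cut out by $f$ boundary coordinates and $e$ others. The special fibre of $\cU_Z$ is locally $Z\times\AA^{e+f}$. In the class, a factor $[1]_1^e\rho^f$ is replaced by $[\AA^1]_1^e([\Gm]_1+\rho)^f$. These agree by~\eqref{eq:basic}.

(2) First take two single refinements. Partition $C$ into smooth subvarieties $Z$, each contained in one boundary stratum and in one part of either refinement, and dilate them all. We check that the result is a single refinement of either one. This is clear over a part that was kept. Suppose that $Z\subset Z_1$, where $Z_1$ was dilated. In coordinates adapted to both, the preimage of $Z$ in $\cU_{Z_1}$ is admissible, and the dilatation along it is $\cU_Z$. This proves the case of two single refinements. For two sequences, fill in a rectangular grid with such squares.

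(3) Let $N$ be the cylinder and $x$ a discrete point in the tube of the cell. Repeated steps along the closure of the centre of $x$ give a directed family of tubes around $x$. By Lemma~\ref{lem:steps}(2), their intersection is $\{\xi\mid x(\xi)=x\}$. By compactness, one of them is contained in $N$ or disjoint from $N$. Choose such a tube for each $x$. Finitely many of them cover the tube of the cell. A common continuation of the corresponding refinements is as required.
\end{proof}

\begin{prop}\label{prop:mu}
There is a unique additive map $\mu_{V,D}$ from cylinders to $\Kp\RV[*]/\Isp$ that sends the tube of each cell to its class.
\end{prop}

\begin{proof}
Let $\cU$ be a log model and $N\subset\tube{\cU_k}$ a cylinder. Refine $(\cU,\cU_k)$ until $N$ is a union of tubes, and let $\mu_\cU(N)$ be the sum of their classes. By Lemma~\ref{lem:refine} this is well defined and additive. If $\cU'$ is obtained from $\cU$ by admissible steps, then $\mu_{\cU'}=\mu_\cU$ on cylinders in $\tube{\cU'_k}$.

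Let $x$ be centred on $\cU_1$ and $\cU_2$. By Corollary~\ref{cor:logfact}, there is a tube around $x$ on whose subcylinders $\mu_{\cU_1}$ and $\mu_{\cU_2}$ agree. By compactness they agree wherever both are defined. Every cylinder is covered by finitely many tubes, again by Corollary~\ref{cor:logfact} and compactness. So the $\mu_\cU$ glue. Uniqueness holds because every cylinder is a finite disjoint union of tubes.
\end{proof}

A nonempty tube contains a type outside $D$: dilate along a smooth centre and take the generic point of the special fibre. Hence a cylinder $N$ is determined by $N\setminus D$.

\subsection{Blow-ups}

Let $W\subset V$ be a smooth irreducible closed subvariety of codimension $m\geq1$ that has normal crossings with $D$. Let $V'$ be the blow-up of $V$ along $W$, and $D'$ the reduced preimage of $D\cup W$. We allow $m=1$.

\begin{prop}\label{prop:blowup}
Let $N$ be a cylinder of $V$, with preimage $N'$ in $V'$. Then
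\[
\mu_{V,D}(N)=\mu_{V',D'}(N')+\mu_{W,D|_W}(N\cap W),
\]
where the last term is omitted if $W\subset D$.
\end{prop}

\begin{proof}
Both sides are additive, so by compactness we may work in a small tube. Locally on $V$, enlarge $D$ to a normal crossings divisor $D^+$ such that $W$ is an intersection of components of $D^+$. Log models for $D^+$ are also log models for $D$. By Lemma~\ref{lem:refine}(3), we may assume that $N$ is the tube of a cell $(\cU,C)$ for $D^+$, with $C$ in a single stratum. If $C$ does not meet the closure $\cW$ of $W$, the formula is clear.

Otherwise $C\subset\cW=\{y_1=\dots=y_m=0\}$ for some coordinates $y_j$. Put $a_j=\rho$ if $y_j$ is a boundary coordinate for $D$, and $a_j=[1]_1$ if not. Then $a_j\equiv\rho+\varepsilon_j$, with $\varepsilon_j=0$ and $\varepsilon_j=[1]_0$ respectively. Let $r$ be the number of further components of $D$ through $C$, and put $\gamma=[C]_{n-m-r}\rho^r$. The left-hand side is $\gamma\prod_ja_j$. The last term on the right is $\gamma\prod_j\varepsilon_j$.

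The blow-up of $\cU$ along $\cW$ is a log model of $(V',D')$, and $N'$ is the tube of $C\times\PP^{m-1}$. Sorting the points of $\PP^{m-1}$ by their first nonzero coordinate gives
\[
\mu_{V',D'}(N')=\gamma\sum_{i=1}^m\rho\prod_{j<i}a_j\prod_{j>i}\bigl([\Gm]_1+a_j\bigr).
\]

On the other hand, $\prod_j(\rho+\varepsilon_j)$ is the class of the set of tuples $\eta$ in which each $\eta_j$ lies in $P$, or is $0$ when $\varepsilon_j\neq0$. A tuple is placed in the degree given by its number of nonzero entries. The zero tuple contributes $\prod_j\varepsilon_j$. Sort the other tuples by the first index $i$ for which $v(\eta_i)$ is minimal, and use the coordinates $\eta_i$ and $\eta_j/\eta_i$. They contribute
\[
\sum_{i=1}^m\rho\prod_{j<i}(\rho+\varepsilon_j)\prod_{j>i}\bigl([\Gm]_1+\rho+\varepsilon_j\bigr).\qedhere
\]
\end{proof}

\subsection{Integration of semi-algebraic sets}

We use three standard results over $K$.

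\begin{enumerate}
\item[(P)] An ideal on a pair that is nonzero on every component becomes monomial in the boundary after a sequence of blow-ups as in Proposition~\ref{prop:blowup}, with centres over its zero locus \cite[Ch.~3]{Ko1}.
\item[(C)] Every pair $(V,D)$ is the restriction to an open subset of a proper pair $(\bar V,\bar D)$ with $\bar V\setminus V\subset\bar D$. This follows from Nagata compactification and \cite[Thm.~10.45]{Ko2}.
\item[(W)] Let $V'\to V$ be a morphism of proper pairs that maps $V'\setminus D'$ isomorphically onto $V\setminus D$. Then $V'$ and $V$ are connected by a chain of such blow-ups and their inverses, with centres in the boundary, in which every pair maps to $V$ \cite[Thm.~0.3.1 and the remarks after it]{AKMW}.
\end{enumerate}

\begin{prop}\label{prop:int}
There is a unique way to assign $\int X\in\Kp\RV[*]/\Isp$ to each semi-algebraic subset $X$ of each variety, such that:
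\begin{enumerate}
\item $\int$ is additive and is unchanged under locally closed immersions of the ambient variety;
\item $\int(N\setminus D)=\mu_{V,D}(N)$ for each pair $(V,D)$ and each cylinder $N$.
\end{enumerate}
Moreover $\LL\int X=[X]$.
\end{prop}

\begin{proof}
We induct on the dimension $n$ of the ambient variety $V_0$. A \emph{resolution} of $X$ consists of:
\begin{itemize}
\item an open $U\subset V_0$ whose complement has dimension less than $n$;
\item a proper pair $(V,D)$ of pure dimension $n$ with $V\setminus D=U$;
\item a cylinder $N$ of $V$ with $N\setminus D=X\cap U$.
\end{itemize}
Resolutions exist. Indeed, on a small smooth $U$ the set $X$ is a Boolean combination of conditions $v(g)\geq0$ with $g$ invertible. By (C) and (P), these finitely many $g$ extend to morphisms $V\to\PP^1$. We are forced to put
\[
\int X=\mu_{V,D}(N)+\int(X\setminus U),
\]
and must show that this does not depend on the resolution.

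By Proposition~\ref{prop:blowup} and induction, the right-hand side is unchanged when we blow up a centre $W$ and replace $U$ by $U\setminus W$. By (P), we can in this way shrink $U$ to any dense open subset. So it suffices to compare two resolutions with the same $U$. They are dominated by a third, and we may assume that one maps to the other. Now apply (W). Each pair in the chain carries the preimage of $N$, and Proposition~\ref{prop:blowup} shows that the value is the same for all of them.

Property (1) follows by choosing common resolutions, and (2) follows from (C). The last assertion follows from~\eqref{eq:liftcell} and induction.
\end{proof}

\subsection{Change of variables}

\begin{prop}\label{prop:change}
If $q\colon G\to X$ is a bijection, then $\int G=\int X$.
\end{prop}

\begin{proof}
We induct on the dimension of the ambient variety of $X$. First we put $q$ in a normal form.

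Let $\xi'\in G$ lie over $\xi$. By Lemma~\ref{lem:hens}, $K(\xi')$ is a finite extension of $K(\xi)$ inside $K(\xi)^h$, say of degree $d$. By the approximation theorem, choose $y\in K(\xi')$ that is congruent to $0$ at $\xi'$ and to $1$ at all other extensions of the valuation of $\xi$. The extension $\xi'$ has local degree one, so the characteristic polynomial $F=\sum a_iY^i$ of $y$ reduces to $Y(Y-1)^{d-1}$. In particular $y$ generates $K(\xi')$, and
\begin{equation}\label{eq:hensel}
v(a_i)\geq0\text{ for all }i,\qquad v(a_0)>0,\qquad v(a_1)=0 .
\end{equation}
Let $V_0$ be a small smooth open subset of the closure of the point underlying $\xi$. Then the hypersurface $\{F=0\}\subset V_0\times\AA^1$ is identified over $V_0$ with a subvariety of the ambient variety of $G$. Conditions~\eqref{eq:hensel} and $v(y)>0$ define a neighbourhood of $\xi'$, on which $q$ is injective by Hensel's lemma.

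By compactness and additivity, we may therefore assume that $X\subset S(V_0)$ satisfies~\eqref{eq:hensel}, and that
\[
G=\{(z,y)\mid z\in X,\ F(z,y)=0,\ v(y)>0\}.
\]
Choose a resolution $(V,D,N)$ of $X$ on which the $a_i$ are morphisms to $\PP^1$. By induction we may assume that $X=N\setminus D$. Conditions~\eqref{eq:hensel} define a cylinder, so they hold on all of $N$. By Lemmas~\ref{lem:steps}(2) and~\ref{lem:refine}(3), we may further assume that $N$ is the tube of a cell $(\cU,C)$ with all $a_i$ regular on $\cU$.

Let $\cU'\subset\cU\times\AA^1$ be the locus where $F=0$ and $\partial F/\partial Y\neq0$. It is \'etale over $\cU$, so it is a log model of its generic fibre, with boundary the preimage of $D$. On $C$ we have $\bar a_0=0$ and $\bar a_1\neq0$. Hence $(\cU',C\times\{0\})$ is a cell with the same class as $(\cU,C)$. Its tube, minus the boundary, is $G$. Proposition~\ref{prop:int}(2) concludes the proof.
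\end{proof}

\subsection{Main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:int} and~\ref{prop:change}, $\int$ is an additive map on $\Kp\VF$ with $\LL\circ\int=\mathrm{id}$. The semigroup $\Kp\RV[*]$ is generated by classes $[Z]_{n-r}\rho^r$, where $Z\subset\cY_k$ and $\cY$ is smooth of relative dimension $n-r$. The lift of such a class is the tube of the cell $(\cY\times\AA^r,Z\times\{0\})$ minus the coordinate hyperplanes. By Proposition~\ref{prop:int}(2), its integral is $[Z]_{n-r}\rho^r$. So $\int\circ\,\LL=\mathrm{id}$. Since $\LL$ is multiplicative, both maps are isomorphisms of semirings.
\end{proof}

\section{Measures}\label{sec:measures}

\subsection{Volume forms}

An object of $\mu_\Gamma\VF[n]$ is a semi-algebraic subset $X$ of a smooth variety of pure dimension $n$, together with a \emph{volume form} $\omega$. This means that $X$ has a finite semi-algebraic partition, and each part comes with a nowhere vanishing $n$-form on an open subvariety containing it.

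Call a set \emph{null} if it lies in a subvariety of dimension less than $n$. Two objects are isomorphic if, after removing null sets, there is a set $G$ with a bijection to each such that the two pulled-back forms have a ratio of valuation zero. The ratio makes sense, because outside a null set $G$ lies in a variety that is \'etale over both ambient varieties.

An object of $\mu_\Gamma\RV[n]$ is an $\RV$-set $R$ of dimension at most $n$ with a \emph{weight} $w\colon R\to\Gamma$, given piecewise by the value of a Laurent monomial. Isomorphisms must preserve weights, and weights add under products. In the notation of~\cite{SV}, $w$ is the additive form of $\omega(\xi)|\xi|$.

The congruence $\Isp^\mu$ is generated by $[1,0]_1\sim[P,v]_1$, where the second entry is the weight. The identities~\eqref{eq:basic} become
\begin{equation}\label{eq:basicmu}
[P,bv]_1=[\Gm,b]_1+[P,b+bv]_1,\qquad[\AA^1,1]_1\equiv[1,0]_1 ,
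\end{equation}
for $b\in\ZZ$. The first is again multiplication by $\pi$. For the second, modulo $\Isp^\mu$ we have
\[
[\AA^1,1]_1\equiv[\Gm,1]_1+[P,1+v]_1=[P,v]_1\equiv[1,0]_1 .
\]

\subsection{Isomorphism of Grothendieck semirings with measures}

\begin{proof}[Proof of Theorem~\ref{thm:measures}]
We follow Section~\ref{sec:int} and keep track of weights. Consider \'etale coordinates $z,t$ on a frame or a log model, where $t$ denotes the torus or boundary coordinates. Put
\[
\eta=dz_1\wedge\dots\wedge dz_{n-r}\wedge\dlog t_1\wedge\dots\wedge\dlog t_r .
\]
Up to a unit, this does not depend on the coordinates.

\emph{Lifting.} If $R$ lies in a frame and has weight $a+\sum b_jv(\xi_j)$, give $\tube R$ the form $\pi^at^b\eta$. The proof of Proposition~\ref{prop:lift} uses three kinds of maps: monomial changes of coordinates, \'etale maps of $\cO$-schemes, and the transfer of a unit coordinate from $t$ to $z$. Each preserves $\eta$ up to a unit, so $\LL$ is well defined. It sends $[1,0]_1$ to $(\cM,dz)$ and $[P,v]_1$ to $(\cM\setminus\{0\},dt)$. So it factors through $\Isp^\mu$.

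\emph{Cylinders.} Let $\omega$ be a rational $n$-form on $V$ whose divisor is supported in $D$. Call a log model \emph{adapted} if locally $\omega=u\pi^at^b\eta$ with $u$ a unit. Every discrete point is centred on an adapted model, by Lemma~\ref{lem:steps}(2), and admissible dilatations of adapted models are adapted. For a cell in an adapted model, give the term $C_r\times P^r$ of its class the weight $a+\sum b_jv(\xi_j)$. Then~\eqref{eq:liftcell} holds with volume forms.

Dilating along $t_1,\dots,t_f$ and $e$ other coordinates replaces $a$ by $a+e+b_1+\dots+b_f$. So Lemma~\ref{lem:refine}(1) follows from~\eqref{eq:basicmu}. Parts (2) and (3) do not involve classes. Hence Proposition~\ref{prop:mu} holds for adapted cells and gives a map $\mu_{V,D,\omega}$.

\emph{Blow-ups.} We claim that $\mu_{V,D,\omega}(N)=\mu_{V',D',\omega}(N')$. In the proof of Proposition~\ref{prop:blowup}, let $b_j$ be the exponent of $y_j$ in $\omega$ when $y_j$ is a boundary coordinate. Put $b_j=1$ otherwise, in accordance with $dy_j=y_j\dlog y_j$. Modulo $\Isp^\mu$, the factor $a_j$ is then $[P,b_jv]_1$ in both cases, and there is no term $\varepsilon_j$. In the $i$-th chart of the blow-up we have
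\[
\prod_jy_j^{b_j}=y_i^{\sum_jb_j}\prod_{j\neq i}(y_j/y_i)^{b_j},
\]
and $\bigwedge_j\dlog y_j$ is preserved up to sign. So the monomial bijections in that proof match the weights on the two sides. This proves the claim.

\emph{Integration.} Given $(X,\omega)$, we may assume after a partition that $\omega$ is a single form. Choose a resolution of $X$ on which $\omega$ has its divisor in $D$, and put $\int(X,\omega)=\mu_{V,D,\omega}(N)$. By (P), (W) and the claim, this does not depend on the resolution, and it vanishes on null sets.

Suppose that $v(\omega'/\omega)=0$ on $X$. On a cell in $N$ that is adapted to both forms, the two weights then agree. So $\int(X,\omega')=\int(X,\omega)$. In the proof of Proposition~\ref{prop:change} we may now discard null sets instead of using induction. The \'etale map $\cU'\to\cU$ preserves $\eta$ up to a unit, so it preserves weighted classes. Thus $\int$ is invariant under isomorphisms in $\mu_\Gamma\VF[n]$.

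Finally, $\LL\circ\int=\mathrm{id}$ by~\eqref{eq:liftcell}. We have $\int\circ\,\LL=\mathrm{id}$ on the generators $Z\times P^r$ with affine weights, exactly as in the proof of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
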